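\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bV}{\mathbb V}
\newcommand{\bW}{\mathbb W}
\newcommand{\bG}{\mathbf G}
\newcommand{\bT}{\mathbf T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fP}{\mathfrak P}
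\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\bQ}{\breve{\mathbb Q}_p}
\newcommand{\lql}{\overline{\mathbb Q}_\ell}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Igusa varieties without Shimura data]{$H^0$ and Hecke orbits of Igusa varieties without Shimura data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach Igusa varieties to simply connected simple groups over totally real fields that are compact at infinity, at an inert prime whose residue degree is large compared with the Newton slopes. No Shimura datum is involved, so the groups $E_8$, $F_4$ and $G_2$ are allowed, as are non-minuscule Newton points. Our main theorem computes the degree $0$ cohomology in the non-basic case. It follows that these Igusa varieties are irreducible and that their monodromy is as large as possible. We then prove the Hecke orbit conjecture for them, in both its discrete and continuous parts. The construction rests on an idea of B\"ultel and on the recent proof of the Hodge conjecture for CM abelian varieties. The main theorem comes from comparing a point count with the trace formula. Endoscopy is removed from this comparison by a sieve, so no stabilization is needed.
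\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Igusa \cite{Igusa} proved that the tower of curves which trivializes the $p$-divisible group over the ordinary locus of a modular curve is irreducible. Similar towers exist over every central leaf of a Shimura variety of PEL type \cite{HT,Man,CS} or of Hodge type \cite{HK}. Kret and Shin \cite{KS} expressed their $H^0$ through one-dimensional automorphic representations. They deduced irreducibility, which van Hoften and Xiao \cite{vHX} obtained independently, and the discrete part of the Hecke orbit conjecture of Chai and Oort. The continuous part is due to D'Addezio and van Hoften \cite{DvH}.

All of these results take place in the special fiber of a Shimura variety. The group must therefore have a Shimura datum, and the Newton point must be bounded by a minuscule cocharacter. Yet the statements mention only a group and a $\sigma$-conjugacy class. The theory of Igusa stacks \cite{Zhang,DvHKZ} also suggests that Igusa varieties are more basic than Shimura varieties, and over function fields they exist for all groups, cf.~\cite[\S4.7]{Zhu}. One would like to know whether the theory over number fields needs Shimura data at all.

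The purpose of this paper is to show that it does not, at primes of large residue degree. We construct Igusa varieties for groups of every Dynkin type, compute their $H^0$, and prove that all Hecke orbits in them are dense.

The computation of $H^0$ follows \cite{KS} in extracting a leading term from the trace formula. There the main difficulty is to stabilize the point count and bound the error terms. Our observation is that only an \emph{upper bound} for the number of points is needed, and only for a set of points of density one. A monodromy argument supplies such a set on which endoscopy plays no role, and positivity then does the rest.

\subsection{The main theorem}\label{sub:main}

Let $p$ be an odd prime and $k=\overline{\F}_p$. Let $F$ be a totally real field of degree $f$ in which $p$ is inert. Let $G$ be a simply connected, absolutely almost simple group over $F$ such that
\begin{itemize}
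\item $G(F\otimes\R)$ is compact, and
\item $G$ is quasi-split over $F_p$.
\end{itemize}
Put $\bG:=\Res_{F/\Q}G$. Fix a non-basic element $b\in\bG(\bQ)$, with Newton cocharacter $\nu_b$ and $\sigma$-centralizer $J_b$. By Shapiro's lemma we view $J_b$ as a group over $F_p$. It is an inner form of a proper Levi subgroup $M$ of $G_{F_p}$. Put
$$\cG:=G(\A_F^{\infty,p})\times J_b(F_p),\qquad d:=\langle2\rho,\nu_b\rangle,$$
where $2\rho$ is the sum of the positive roots of $\bG$ for an order making $\nu_b$ dominant.

Choose a faithful representation $V$ of $G$ over $F$, with an invariant totally positive definite symmetric form. A reductive group is the stabilizer of finitely many tensors. So there is an integer $a\ge1$ such that, with
$$W:=(V\oplus F)^{\otimes a},\qquad \cR:=\End_G(W),$$
the group $G$ consists exactly of those elements of $\GL(V)$ whose action on $W$ commutes with $\cR$. Our standing hypothesis on $b$ is the following.

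\smallskip
\noindent\textbf{(sl)} The slopes of $\nu_b$ on $V$ lie in $[-c/f,c/f]$ for a positive integer $c$ with $2ac\le f$.
\smallskip

Let $L$ be the compositum of $F$ and an imaginary quadratic field in which $p$ splits, and write $p\cO_L=\fP\overline\fP$. Let $B$ be the reduction to $k$ of a polarized abelian variety with complex multiplication by $L$, chosen so that $B[\fP^\infty]$ has slope $c/f$. There is a classical Igusa variety $\Ig(\bV)$ of unitary type. It parametrizes polarized abelian varieties $A$ with an action of $L$, up to isogeny, together with isometries $\eta$ from $V\otimes_FH^1(B)$ to $H^1(A)$ in prime-to-$p$ \'etale cohomology and in crystalline cohomology. In the crystalline case the Frobenius of the source is twisted by $b$. Through $\eta$, each element of $\cR$ becomes a cohomology class on a power of $A\times B$.

\begin{thmx}\label{thmA}
The points of $\Ig(\bV)(k)$ at which all elements of $\cR$ are classes of algebraic cycles with rational coefficients are the $k$-points of a nonempty closed perfect subscheme $\Ig_b$, which is stable under $\cG$. For every sufficiently small compact open subgroup $K\subset\cG$, the quotient $\Ig_{b,K}:=\Ig_b/K$ is a normal perfect variety of pure dimension $d$, and $\Ig_b\to\Ig_{b,K}$ is a $K$-torsor.
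\end{thmx}

For example, let $G$ be of type $E_8$ and let $V$ be its Lie algebra. Then $a=2$ works, since $G$ is the stabilizer of the bracket. Let $b$ correspond to $\theta^\vee(p)\in G(F_p)$ under Shapiro's lemma, where $\theta$ is the highest root. Then $c=2$, so (sl) holds for all $f\ge8$, and $\Ig_b$ has dimension $58$. In the same way, any given cocharacter of a split group satisfies (sl) once $f$ is large.

Our main theorem is the following.

\begin{thmx}\label{thmB}
The $\cG$-module $H^0(\Ig_b,\lql)$ is the trivial one-dimensional representation.
\end{thmx}

Since $G$ is simply connected, its only one-dimensional automorphic representation is the trivial one. Thus Theorem \ref{thmB} is the formula of \cite[Thm.~A]{KS} in our setting.

\subsection{Application to irreducibility and monodromy}

Theorem \ref{thmB} contains the analogue of Igusa's theorem.

\begin{thmx}\label{thmC}
Each $\Ig_{b,K}$ is irreducible, and the monodromy homomorphism $\pi_1(\Ig_{b,K})\to K$ is surjective.
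\end{thmx}

In particular we obtain families of abelian varieties whose adelic geometric monodromy group is a prescribed small open subgroup of $E_8(\A_F^{\infty,p})$.

\subsection{Application to the Hecke orbit conjecture}

The quotients of $\Ig_b$ by compact open subgroups of $J_b(F_p)$ play the role of central leaves. The next theorem is the Hecke orbit conjecture for all of them at once.

\begin{thmx}\label{thmD}
The $G(\A_F^{\infty,p})$-orbit of every $k$-point of $\Ig_b$ is Zariski dense in $\Ig_b$.
\end{thmx}

Theorem \ref{thmB} gives the discrete part. For the continuous part we follow the method of \cite{DvH}.

\subsection{Some details on the proof of Theorem \ref{thmB}}

By the Lang--Weil estimate, we must show that $\Ig_{b,K}$ has at most $(1+o(1))q^{jd}$ points over $\F_{q^j}$. Each such point has a Frobenius element, which defines a stable conjugacy class over $F$. We call the point \emph{generic} if, roughly speaking, the centralizer of this element is a torus whose Galois group contains the Weyl group.

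An argument of Chai \cite{Chai} shows that every component has full monodromy at a set of primes of positive density. A sieve then shows that almost all points are generic. For a generic class, the Kottwitz obstruction either vanishes or does not affect the sum of orbital integrals. This lets us bound the number of generic points, class by class, by the corresponding terms in the trace formula for $G$ itself.

All other geometric terms are nonnegative, so the whole trace is an upper bound. On the spectral side the trivial representation contributes at most $q^{jd}$. The others contribute $o(q^{jd})$, by the estimate of Casselman and Howe--Moore used in \cite{KS}.

\subsection{A remark on the hypotheses}

We do not construct Igusa varieties when (sl) fails. In particular we say nothing about $E_8$ over $\Q$. Nor do we compute the cohomology in positive degrees. The construction uses two recent preprints \cite{OAI1,OAI2}, through Theorem \ref{thm:motives} only.

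\subsection{Work of B\"ultel}

The idea behind Theorem \ref{thmA} is due to B\"ultel \cite{Bul1,Bul2}. The tensor product of abelian varieties with $L$-action is again an abelian variety if their signatures are supported on disjoint sets of embeddings. In characteristic $p$, this can be arranged by isogenies. Tensors then become endomorphisms and cut out subvarieties. B\"ultel used this to produce abelian varieties with given monodromy, and models with good reduction for arithmetic quotients of all bounded symmetric domains. Changes of signature by isogenies also underlie the exotic Hecke correspondences of \cite{XZ}. Theorem \ref{thmA} should be viewed as the form this idea takes for Igusa varieties. Our main contributions are Theorems \ref{thmB}--\ref{thmD} and the counting argument.

\subsection{A guide for the reader}

Section \ref{sec:prelim} recalls what we need about motives and proves the trace formula estimate. Section \ref{sec:unitary} constructs tensor powers on unitary Igusa varieties. Theorem \ref{thmA} is proved in \S\ref{sec:Igusa}, Theorem \ref{thmB} in \S\ref{sec:coh}, and the applications in \S\ref{sec:apps}. A reader who grants Theorem \ref{thmA} needs only \S\ref{sec:prelim} and \S\ref{sub:Frob} to follow \S\ref{sec:coh}.

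\subsection{Notation}\label{sub:notation}

The data of \S\ref{sub:main} are fixed throughout.
\begin{itemize}
\item $\bQ=W(k)[1/p]$, with Frobenius $\sigma$. We identify an algebraic closure of $\bQ$ with $\C$.
\item A \emph{perfect variety} is the perfection of a separated $k$-scheme of finite type. Perfection changes neither the topology nor the \'etale covers.
\item $\Gamma=\Gal(\overline F/F)$, and $\Omega$ is the absolute Weyl group of $G$.
\item After $\sigma$-conjugation we assume that $b\in\bG(\Q_q)$ and $b\sigma(b)\cdots\sigma^{r-1}(b)=(r\nu_b)(p)$, where $q=p^r$. We are free to replace $r$ by a multiple. Put $\zeta:=(r\nu_b)(p)$. It is central in $J_b(F_p)$, and we also view it as a central element of $M(F_p)$.
\item $P=MN$ is the parabolic subgroup such that $\zeta$ contracts $N$. Thus $\delta_P(\zeta)=q^{-d}$.
\item Compact open subgroups $K=K^pK_p\subset\cG$ are products of local subgroups. Haar measures give $K^p$ and $K_p$ volume $1$.
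\end{itemize}

\section{Preliminaries on motives and the trace formula}\label{sec:prelim}

\subsection{Abelian motives over $k$}

Let $\Mot(k)$ be the Tannakian category of numerical motives generated by abelian varieties over $k$. The functor $h^1$ embeds abelian varieties up to isogeny fully faithfully in it.

\begin{theorem}[\cite{OAI1,OAI2,Mil99,Mil02}]\label{thm:motives}
The following hold.
\begin{enumerate}
\item Prime-to-$p$ \'etale cohomology and crystalline cohomology define fiber functors on $\Mot(k)$.
\item Let $A$ be an abelian variety over $\overline\Q$ with good reduction. The \'etale and crystalline specializations of a Hodge class on $A$ are the classes of a single rational algebraic cycle on the reduction. In particular there is a tensor functor $\mathrm{red}$ from Hodge structures of CM type to $\Mot(k)$, compatible with realizations.
\item Let $H$ be a polarized Hodge structure of CM type and weight $1$, not necessarily effective. If the slopes of $\mathrm{red}(H)$ lie in $[0,1]$, then $\mathrm{red}(H)$, with its bilinear form, is $h^1$ of a polarized abelian variety.
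\end{enumerate}
\end{theorem}

\begin{proof}
The Hodge conjecture for CM abelian varieties is proved in \cite{OAI1}. By \cite{Mil99} it implies the Tate conjecture for abelian varieties over finite fields, together with the equality of numerical and homological equivalence. This gives (1). Part (2) is proved in \cite{OAI2}.

In (3), the motive is of the form $h^1(A)$ by the Tate conjecture and Honda--Tate theory. By \cite{Mil02}, the category $\Mot(k)$ has a polarization for which both the reductions of Hodge-theoretic polarizations and the forms of ample divisors are positive. So our form differs from an ample form by a symmetric endomorphism with totally positive eigenvalues, and is itself ample.
\end{proof}

\subsection{Generic conjugacy classes}\label{sub:generic}

Fix a compact open subgroup $K\subset\cG$. Let $\Sigma$ be the set of odd primes $\ell\ne p$ such that $\ell$ splits completely in $F$, the group $\bG_{\Q_\ell}$ is split, and $K_\ell$ is hyperspecial. This set has positive density.

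Let $G^*$ be the quasi-split inner form of $G$, and let $\mathfrak c$ be their common variety of semisimple conjugacy classes. There is also a natural map $J_b\to\mathfrak c_{F_p}$. Every point of $\mathfrak c(F)$ comes from a semisimple $\gamma_0\in G^*(F)$ by \cite[Thm.~4.1]{Kot82}. An element of $\cG$ or of $G(\A_F^\infty)$ \emph{lies over} $\gamma_0$ if each of its components has the same image in $\mathfrak c$ as $\gamma_0$. Below, type $C$ includes $A_1$ and $B_2$.

\begin{definition}\label{def:generic}
A regular semisimple element $\gamma_0\in G^*(F)$ with centralizer $T$ is \textbf{generic} if
\begin{enumerate}
\item the image of $\Gamma$ in $\Aut X_*(T)$ contains $\Omega$, and
\item when $G$ has type $C$, the element $\det(\gamma_0^2-1)\in F$, computed in the standard representation, has odd valuation at some place above $\Sigma$.
\end{enumerate}
\end{definition}

Let $\mathcal H$ be either $\cG$ or $G(\A_F^\infty)$, and let $\gamma\in\mathcal H$ lie over a generic $\gamma_0$. The groups $G_{F_v}$, for finite $v$, and $J_b$ have trivial $H^1$. So the conjugacy classes of $\mathcal H$ in the stable class of $\gamma$ form a torsor under $\bigoplus_{v\nmid\infty}H^1(F_v,T)$. Recall the exact sequence of Tate and Nakayama:
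\begin{equation}\label{eq:TN}
1\to\ker^1(F,T)\to H^1(F,T)\to\bigoplus_vH^1(F_v,T)\to X_*(T)_\Gamma .
\end{equation}
By a \emph{packet} we mean an orbit of the kernel of $\bigoplus_{v\nmid\infty}H^1(F_v,T)\to X_*(T)_\Gamma$ on this torsor. All orbital integrals are formed with one fixed Haar measure on $T(\A_F^\infty)$.

\begin{lemma}\label{lem:packet}
Let $\Phi=1_{K^p}\otimes\phi_p$ be a test function on $\mathcal H$. There are $|X_*(T)_\Gamma|$ packets, and the sum of the orbital integrals of $\Phi$ over each of them equals $|X_*(T)_\Gamma|^{-1}SO_\gamma(\Phi)$.
\end{lemma}

\begin{proof}
Suppose that $G$ is not of type $C$. Then every root $\alpha$ is primitive in the weight lattice, so $\alpha^\vee=x-s_\alpha x$ for some $x\in X_*(T)$. The coroots generate $X_*(T)$. Hence $X_*(T)_\Gamma=0$ and there is one packet.

In type $C_n$ we have $X_*(T)_\Gamma=\Z/2$. Let $v$ be a place as in Definition \ref{def:generic} (2). Let $g\in\mathrm{GSp}_{2n}(\cO_v)$ have as multiplier a non-square unit $u$. Conjugation by $g$ preserves $\Phi$. It translates the torsor by the image of $u$ in $H^1(F_v,T)$.

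Write $E^+=F_v[\gamma_0+\gamma_0^{-1}]$. The image of $u$ in $\Z/2$ is the Hilbert symbol
$$\big(u,(\gamma_0-\gamma_0^{-1})^2\big)_{E^+}=\big(u,(-1)^n\det(\gamma_0^2-1)\big)_{F_v}=-1 .$$
So there are two packets, and $g$ exchanges them.
\end{proof}

\subsection{A trace formula estimate}\label{sub:estimate}

Let $\phi$ be the characteristic function of a compact open subset of $K_p$ that is stable under $K_p$-conjugation and consists of regular semisimple elements of $J_b$. For $j\ge1$ put
$$\phi^{(j)}(g):=\phi(\zeta^{-j}g),\qquad \Phi_j:=1_{K^p}\otimes\phi^{(j)} .$$

The valuations of the eigenvalues of an element of $\zeta^jK_p$ are given by $jr\nu_b$. So an element of $G(\overline F_p)$ that conjugates one such element to another centralizes $\nu_b$. It follows that the elements of $\zeta^jK$ over a given generic $\gamma_0$ lie in a single stable class of $\cG$. Write $SO_{\gamma_0}(\Phi_j)$ for the stable orbital integral over this class, or $0$ if there is no such element. When $T(F\otimes\R)$ is compact, put
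$$a(\gamma_0):=\vol\big(T(F)\backslash T(\A_F^\infty)\big)\cdot|\ker^1(F,T)|\cdot|X_*(T)_\Gamma|^{-1}.$$

\begin{proposition}\label{prop:estimate}
As $j\to\infty$,
$$\sum_{\gamma_0}a(\gamma_0)\,SO_{\gamma_0}(\Phi_j)\le(1+o(1))\,q^{jd},$$
where $\gamma_0$ runs over the generic stable classes whose centralizers are compact at infinity.
\end{proposition}

\begin{proof}
The function $\phi$ has regular support, and every maximal torus of $J_b$ transfers to the quasi-split group $M$. So there is a \emph{nonnegative} test function $\phi^*$ on $M(F_p)$, supported on compact regular elements, with the same stable orbital integrals as $\phi$. The Weyl integration formula gives $\int\phi^*=\int\phi\le1$. Define $\phi^{*,(j)}$ by translating by $\zeta^j$.

Every element in the support of $\phi^{*,(j)}$ contracts $N$. Apply \cite[Lem.~3.1.2]{KS} to $\delta_P^{-1/2}\phi^{*,(j)}$. We obtain a test function $f_j$ on $G(F_p)$ with the following two properties.
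\begin{itemize}
\item For semisimple $g$, we have $O_g(f_j)=O^M_m(\phi^{*,(j)})$ if $g$ is conjugate to some $m\in M(F_p)$ that contracts $N$, and $O_g(f_j)=0$ otherwise.
\item For irreducible $\pi_p$, we have $\Tr(f_j|\pi_p)=\Tr(\delta_P^{-1}\phi^{*,(j)}|(\pi_p)_N)$, where $(\pi_p)_N$ is the unnormalized Jacquet module.
\end{itemize}
In particular $1_{K^p}\otimes f_j$ and $\Phi_j$ have the same stable orbital integral over $\gamma_0$, cf.~\cite[Cor.~3.1.3]{KS}.

Let $t_j$ be the trace of $1_{K^p}\otimes f_j$ on $L^2(G(F)\backslash G(\A_F^\infty))$. The quotient is compact, so
$$t_j=\sum_\gamma\vol\big(G_\gamma(F)\backslash G_\gamma(\A_F^\infty)\big)\,O_\gamma(1_{K^p}\otimes f_j),$$
summed over the conjugacy classes of $G(F)$. Every term is nonnegative.

Let $\gamma_0$ contribute to the sum in the proposition. Then some element of $G(\A_F^\infty)$ lies over $\gamma_0$. Since $T$ and $G$ are compact at infinity, exactly one conjugacy class of $G(F\otimes\R)$ lies over $\gamma_0$. By \cite[Thm.~6.6]{Kot86} and the Hasse principle for $G$, the classes over $\gamma_0$ that meet $G(F)$ form one packet. Each of them contains $|\ker^1(F,T)|$ rational classes. By Lemma \ref{lem:packet}, these terms add up to $a(\gamma_0)SO_{\gamma_0}(\Phi_j)$. So the sum in the proposition is at most $t_j$.

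Now expand $t_j$ spectrally. If $\pi$ contributes, then $(\pi_p)_N$ has a nonzero vector fixed by an open subgroup that does not depend on $j$. By Jacquet's lemma the same is true of $\pi_p$. So $\pi$ belongs to a finite set independent of $j$.

The trivial representation contributes $q^{jd}\int\phi^*\le q^{jd}$. For any other $\pi$, strong approximation shows that $\pi_p$ is nontrivial, hence infinite-dimensional. By the theorem of Casselman and Howe--Moore \cite[Prop.~2.1.3]{KS}, all eigenvalues of $\zeta$ on $(\pi_p)_N$ then have absolute value less than $1$. Such a $\pi$ contributes $o(q^{jd})$.
\end{proof}

\section{Unitary Igusa varieties and tensor products}\label{sec:unitary}

\subsection{Igusa varieties attached to framings}\label{sub:framings}

By an \emph{$L$-abelian scheme} we mean an abelian scheme up to isogeny, with an action of $L$ and a polarization whose Rosati involution induces complex conjugation on $L$. Isomorphisms preserve the polarization exactly, not just up to a scalar.

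A \emph{framing} $\bV=(\bV^p,\bV_p)$ consists of a finite free $L\otimes\A^{\infty,p}$-module $\bV^p$ and an isocrystal $\bV_p$ over $k$ with $L$-action and slopes in $[0,1]$. Each carries a perfect alternating form, valued in the Tate twist $(-1)$, which induces complex conjugation on $L$.

Let $\Ig(\bV)$ be the functor on perfect $k$-schemes that classifies $L$-abelian schemes $A$ with $L$-linear isometries
$$\eta^p:\bV^p\to H^1(A,\A^{\infty,p}),\qquad \eta_p:\bV_p\to H^1_\cris(A),$$
where $\eta_p$ is an isomorphism of $F$-isocrystals. Over a perfect base, $\eta_p$ amounts to a quasi-isogeny of $p$-divisible groups. The group $\Aut(\bV)$ acts on the right by composition.

Let $\Lambda\subset\bV_p$ be a self-dual Dieudonn\'e lattice stable under $\cO_L$. Let $\cM_\Lambda$ be the PEL moduli scheme over $W(k)$ of abelian schemes up to prime-to-$p$ isogeny, with an action of $\cO_{L,(p)}$ having the signature of $\Lambda$, a prime-to-$p$ polarization, and an isometry $\eta^p$. At each small finite level it is smooth and quasi-projective. It is a union of components of the integral canonical model of a unitary Shimura variety in the sense of \cite[\S\S3--4]{RSZ}.

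Using $\eta_p(\Lambda)$ to choose a representative of $A$ gives a map $\Ig(\bV)\to\cM_\Lambda$. By \cite[\S4.3]{CS}, it makes $\Ig(\bV)$ an $\Aut(\Lambda)$-torsor over the perfection of a central leaf. So $\Ig(\bV)$ is a separated perfect scheme, and its quotients by small compact open subgroups of $\Aut(\bV)$ are perfect varieties.

\subsection{Moving the signature}

The embeddings $L\to\bQ$ that induce $\fP$ form a CM type $\Psi$. We identify $\Psi$ with $\Z/f$ so that $\sigma$ acts by adding $1$. The \emph{support} of $\Lambda$ is the set of $\tau\in\Psi$ that occur in the Hodge filtration $\mathrm{Fil}^1\subset\Lambda/p\Lambda$.

\begin{lemma}\label{lem:lattice}
Let $1\le n\le f$. Suppose that the $\fP$-part of $\bV_p$ has slopes in $[0,n/f]$. Then every set of $n$ consecutive elements of $\Psi$ contains the support of some $\Lambda$.
\end{lemma}

\begin{proof}
Write the $\fP$-part as $\bigoplus_{\tau\in\Z/f}D_\tau$, so that the Frobenius $\varphi$ maps $D_{\tau-1}$ to $D_\tau$. The operator $\varphi^f$ on $D_0$ has slopes in $[0,n]$. By the Dieudonn\'e--Manin classification there is a lattice $Q\subset D_0$ with $p^nQ\subset\varphi^fQ\subset Q$. Put $Q_i=\varphi^fQ+p^iQ$. Then $Q_0=Q$, $Q_n=\varphi^fQ$ and $pQ_i\subset Q_{i+1}\subset Q_i$. Define
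$$\Lambda_\tau:=\varphi^{\tau-f}Q_{n-\tau}\quad(0\le\tau\le n),\qquad \Lambda_\tau:=\varphi^{\tau-f}Q\quad(n\le\tau\le f).$$
Then $\Lambda_0=\Lambda_f=Q$ and $p\Lambda_\tau\subset\varphi\Lambda_{\tau-1}\subset\Lambda_\tau$. The second inclusion is an equality unless $1\le\tau\le n$.

Let $\Lambda$ be the sum of $\bigoplus_\tau\Lambda_\tau$ and its dual in the $\overline\fP$-part. Its support lies in a set of $n$ consecutive embeddings. We can move this set at will by changing the origin of $\Z/f$.
\end{proof}

\subsection{Tensor products}\label{sub:tensor}

Let $B_0$ be a polarized abelian scheme over $W(k)$ with complex multiplication by $\cO_L$, such that $B_0[\fP^\infty]$ is \'etale and the polarization has degree prime to $p$.

In any realization, $H^1(A)\otimes_LH^1(B_0)^{-1}$ carries a Hermitian form, the ratio of the two skew-Hermitian forms. For $L$-abelian schemes $A_1,\dots,A_a$, we therefore obtain an alternating form on
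$$H^1(A_1)\boxtimes\cdots\boxtimes H^1(A_a):=H^1(A_1)\otimes_L\cdots\otimes_LH^1(A_a)\otimes_LH^1(B_0)^{\otimes(1-a)} .$$
We use the same notation for motives and for framings.

\begin{proposition}\label{prop:tensor}
Let $\Lambda_1,\dots,\Lambda_a$ have pairwise disjoint supports. Put $\cM=\prod_i\cM_{\Lambda_i}$, with universal abelian schemes $\cA_i$. There is an $L$-abelian scheme $\cC$ over $\cM$ together with $L$-linear isometries
\begin{equation}\label{eq:tensor}
H^1(\cA_1)\boxtimes\cdots\boxtimes H^1(\cA_a)\simeq H^1(\cC)
\end{equation}
of prime-to-$p$ \'etale sheaves, and of $F$-isocrystals on $\cM_k$. These data are equivariant for the prime-to-$p$ Hecke action. At each $k$-point, the isometries are the realizations of one isomorphism in $\Mot(k)$.
\end{proposition}

\begin{proof}
Consider the left side of \eqref{eq:tensor} as a polarized variation of Hodge structure over $\cM_\C$. Let $\tau\in\Psi$. The $\tau$-part of $H^1(B_0)$ has type $(0,1)$. The $\tau$-part of $H^1(\cA_i)$ is purely of type $(0,1)$ for all but at most one $i$. So the $\tau$-part of the product has only the types $(1,0)$ and $(0,1)$. By conjugation the same holds for $\overline\tau$.

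The tensor product of Hermitian spaces therefore defines a morphism between the unitary Shimura data of \cite{RSZ}. It respects hyperspecial subgroups, because a tensor product of self-dual lattices is self-dual. By the functoriality of canonical models, the resulting morphism is defined over $\bQ$. By the extension property \cite[Thm.~2.3.8]{Kis}, it extends to $\cM$. Let $\cC$ be the pullback of the universal abelian scheme.

By construction, \eqref{eq:tensor} holds for $\ell$-adic sheaves on the generic fiber, for every $\ell$. For $\ell\ne p$ it extends to $\cM$ by normality. For $\ell=p$ the sheaves involved are crystalline and associated with the crystalline cohomology of the abelian schemes. The functor from crystalline sheaves to $F$-isocrystals commutes with tensor products \cite{Fal,TT}. This gives the isometry of $F$-isocrystals.

Finally, by smoothness a $k$-point lifts to a point at which the abelian varieties are defined over $\overline\Q$. There \eqref{eq:tensor} is a Hodge class. Its $p$-adic and de Rham components correspond under the comparison isomorphism \cite{Bla}. Now apply Theorem \ref{thm:motives} (2).
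\end{proof}

\section{Igusa varieties}\label{sec:Igusa}

In this section we prove Theorem \ref{thmA} and describe the action of Frobenius.

\subsection{Infinite-level Igusa varieties}\label{sub:infinite}

From now on $\bV:=V\otimes_FH^1(B)$, where the Frobenius of $\bV_p$ is $b\circ(1\otimes\varphi)$. Put
$$\bV^+:=\bV\oplus H^1(B),\qquad \bW:=(\bV^+)^{\boxtimes a}=W\otimes_FH^1(B)^{\boxtimes a}.$$
By (sl), the $\fP$-parts of $\bV^+_p$ and $\bW_p$ have slopes in $[0,2c/f]$ and $[0,1]$ respectively. So $\bV$, $\bV^+$ and $\bW$ are framings.

The algebra $\cR$ and the group $\Aut(\bV)$ both act on $\bW$. The subgroup of $\Aut(\bV)$ that commutes with $\cR$ is $\cG$. Indeed, a point $g$ of the unitary group of $V\otimes_FL$ that commutes with $\cR$ is a point of $\Res_{L/F}G_L$. Thus $g$ is both orthogonal and unitary, which forces $g=\overline g$.

Choose $a$ disjoint sets of $2c$ consecutive elements of $\Psi$. By Lemma \ref{lem:lattice} there are lattices $\Lambda_1,\dots,\Lambda_a\subset\bV_p^+$ supported in them. Sending $A$ to $A\times B$ gives a map $\Ig(\bV)\to\Ig(\bV^+)\to\prod_i\cM_{\Lambda_i}$, along which each $\cA_i$ pulls back to $A\times B$ up to isogeny. Pull back $\cC$ and trivialize its cohomology by \eqref{eq:tensor}. This defines a morphism
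$$\Theta:\Ig(\bV)\to\Ig(\bW).$$

The algebra $\cR$ is stable under taking adjoints. So $\cR\otimes_FL$ is generated over $L$ by a finite set $\cS$ of unitary elements, for instance Cayley transforms of skew-Hermitian elements. We view $\cS$ as a subset of $\Aut(\bW)$.

\begin{definition}
The \textbf{Igusa variety} $\Ig_b\subset\Ig(\bV)$ is the preimage under $\Theta$ of the locus in $\Ig(\bW)$ fixed by $\cS$. It is a closed perfect subscheme.
\end{definition}

\begin{lemma}\label{lem:points}
A point $x=(A,\eta)\in\Ig(\bV)(k)$ lies in $\Ig_b$ if and only if $\eta$ carries every $s\in\cR$ to the realization of an endomorphism $s_x$ of the motive $h^1(A\times B)^{\boxtimes a}$. Consequently $\Ig_b$ is stable under $\cG$.
\end{lemma}

\begin{proof}
The point $\Theta(x)$ is fixed by $\cS$ exactly when each element of $\cS$, or equivalently of $\cR$, is induced by an endomorphism of $h^1(\cC_x)$. By Proposition \ref{prop:tensor}, this motive is $h^1(A\times B)^{\boxtimes a}$. The criterion is invariant under $\cG$, and $k$-points are dense in $\Ig_b$.
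\end{proof}

\subsection{Finite-level Igusa varieties}

Let $K'\subset\Aut(\bV)$ be a small compact open subgroup that stabilizes all the $\Lambda_i$. Then $\cC$ descends to an abelian scheme on the perfect variety $\Ig(\bV)/K'$, corresponding to a $K'$-stable lattice in $\bW$.

\begin{lemma}\label{lem:finite}
Let $K$ be an open subgroup of $K'\cap\cG$. Then $\Ig_b$ is a $K$-torsor over a perfect variety $\Ig_{b,K}$, which is the perfection of a finite scheme over $\Ig(\bV)/K'$.
\end{lemma}

\begin{proof}
We may assume that $K=K'\cap\cG$. Choose $n\ge1$ such that $n\cS$ preserves the lattice. Consider the tuples $(e_s)_{s\in\cS}$ of self-quasi-isogenies of $\cC$ that preserve the $L$-action and the polarization, with each $ne_s$ an endomorphism. They are parametrized by a finite scheme over $\Ig(\bV)/K'$. Let $\mathcal E$ be its perfection.

After pullback to $\Ig(\bV)$, the tuple $(\eta^{-1}e_s^*\eta)_s$ consists of automorphisms of the constant object $\bW$. Over a perfect base these are constant on connected components. So the $K'$-conjugacy class of the tuple is constant on each connected component of $\mathcal E$.

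Let $\Ig_{b,K}$ be the union of the components on which this class is that of $(s)_s$. Over it, $\Ig_b$ is the locus where the tuple equals $(s)_s$. This is a torsor under the centralizer of $\cS$ in $K'$, which is $K$.
\end{proof}

Henceforth $K$ is always as in Lemma \ref{lem:finite}.

\subsection{Nonemptiness}

\begin{proposition}\label{prop:nonempty}
The scheme $\Ig_b$ is nonempty.
\end{proposition}

\begin{proof}
The class of $b$ comes from a basic element of $M$, hence from an elliptic maximal torus of $M$ \cite[Prop.~5.3, 6.2]{Kot85}. By weak approximation, this torus is conjugate to $T_{F_p}$ for a maximal torus $T\subset G$ over $F$. Put $\bT=\Res_{F/\Q}T$. There is then a cocharacter $\mu$ of $\bT$ whose average over the decomposition group at $p$ is conjugate to $\nu_b$.

Since $\bT(\R)$ is compact, every complex conjugation acts on $X_*(\bT)$ by $-1$. So $\mu$ gives each representation of $\bT$ a Hodge structure of CM type and weight $0$, with Weil operator $\mu(-1)$.

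We have $H^1(\R,\bT)=\bT(\R)[2]$, and the map $H^1(\Q,\bT)\to H^1(\R,\bT)$ is surjective. Choose a $\bT$-torsor over $\Q$ whose class at infinity is $\mu(-1)$. Twisting by it gives a tensor functor $X\mapsto X'$ from $\Rep(\bG)$ to Hodge structures of CM type. If $\psi$ is the definite form on $V$, the form on $V'_\R$ is isomorphic to $\psi(\cdot,\mu(-1)\cdot)$, compatibly with $\bT$. So it polarizes $V'$.

By the theorems of Kneser and Lang, every $\bG$-torsor over $\Q$ is trivial over $\A^{\infty,p}$. So the \'etale realization of $X\mapsto\mathrm{red}(X')$ is isomorphic to the forgetful functor. The crystalline realization is a $\bG$-isocrystal. By the Shimura--Taniyama formula its Newton point is that of $b$, after replacing $\mu$ by $\mu^{-1}$ if the sign convention requires it. As $\bG$ is simply connected, the Newton point determines the isocrystal \cite[4.13]{Kot97}.

Let $\widetilde B$ be the CM lift of $B$. By Theorem \ref{thm:motives} (3), we have $\mathrm{red}(V'\otimes_FH^1(\widetilde B))=h^1(A)$ for an $L$-abelian variety $A$. The two isomorphisms of tensor functors provide $\eta^p$ and $\eta_p$. The elements of $\cR$ are morphisms in $\Rep(\bG)$, so $(A,\eta)$ satisfies the criterion of Lemma \ref{lem:points}.
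\end{proof}

\subsection{Local structure}\label{sub:local}

Let $\mathfrak u$ be the negative slope part of the isocrystal $\End_F(V)\otimes_\Q\bQ$ defined by $b$. Let $U$ be the unipotent group over $\bQ$ with Lie algebra $\mathfrak u$. Put $\mathfrak u_G:=\mathfrak u\cap\Lie\bG_{\bQ}$. The slopes of $\mathfrak u_G$ add up to $-d$.

We recall some facts from \cite[\S\S4.2--4.3]{CS} and \cite{Kim}. The moduli description of $\Ig(\bV)$ holds over all $k$-algebras, if $\eta_p$ is read as a quasi-isogeny. The identity component $\widetilde U$ of the formal group of self-quasi-isogenies of the framing acts on it. By Serre--Tate theory, for $x\in\Ig(\bV)(k)$ the map $u\mapsto xu$ identifies $\widetilde U$ with the completion of $\Ig(\bV)/K'$ at the image of $x$. Completions of perfect varieties are taken along finitely generated ideals.

Let $R$ be a quotient of a perfect $k$-algebra by a finitely generated ideal, with $R_{\mathrm{red}}=k$. Then \cite[Thm.~A]{SW} gives
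$$\widetilde U(R)=\{u\in U(B^+_\cris(R)):b\varphi(u)b^{-1}=u\}.$$

\begin{proposition}\label{prop:local}
The completion of $\Ig_{b,K}$ at each $k$-point is isomorphic to $\mathrm{Spf}\,k[[t_1^{1/p^\infty},\dots,t_d^{1/p^\infty}]]$. In particular $\Ig_{b,K}$ is normal of pure dimension $d$.
\end{proposition}

\begin{proof}
Let $x\in\Ig_b(k)$ and $u\in\widetilde U(R)$. Write $u_W=(u\oplus1)^{\otimes a}$ for the induced self-quasi-isogeny of the framing $\bW$. We claim that
$$\Theta(xu)=\Theta(x)u_W .$$

A perfect scheme is formally \'etale over $k$, so we may divide $R$ by a nilpotent ideal. The scheme $\cM$ is pro-\'etale over a scheme of finite type. Hence we may assume that $xu$ and $x$ have the same image in $\cM(R)$. Then the $\cA_i$, the scheme $\cC$ and the isometry \eqref{eq:tensor} are constant over $R$. Passing from $x$ to $xu$ changes only the crystalline trivialization of each $\cA_i$, by $u\oplus1$. This changes the trivialization of $\cC$ by $u_W$, which proves the claim.

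For $s\in\cS$ we have $\Theta(x)u_Ws=\Theta(x)s^{-1}u_Ws$. So $xu$ lies in $\Ig_b$ if and only if $u_W$ commutes with $\cR$. This means that $u\in\bG(B^+_\cris(R))$, or equivalently that
$$\log u\in(\mathfrak u_G\otimes B^+_\cris(R))^{\varphi=1}.$$
The right side is the set of $R$-points of the universal cover of a connected $p$-divisible group of dimension $d$. This universal cover has the stated form \cite[\S3.1]{SW}. Both formal schemes are colimits of spectra of rings $R$ as above, so they agree.

It follows that a model of finite type of $\Ig_{b,K}$ is unibranch of dimension $d$ at every closed point. Its perfection is therefore normal.
\end{proof}

This completes the proof of Theorem \ref{thmA}.

\subsection{Frobenius}\label{sub:Frob}

Enlarge $q$ so that $B$, with its structures, and the lattices in use are defined over $\F_q$. Let $\pi_B\in L$ be the Frobenius of $B$. Then $\bV$, the scheme $\Ig(\bV)$ and the action of $\cG$ descend to $\F_q$. The $q$-Frobenius of $\bV$ is $\pi_B$ on $\bV^p$ and $\zeta\pi_B$ on $\bV_p$.

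For $x=(A,\eta)$, the relative Frobenius $A\to A^{(q)}$ divided by $\pi_B$ preserves polarizations. It shows that the Galois conjugate of $x$ is
\begin{equation}\label{eq:Frob}
x^{(q)}=x\zeta .
\end{equation}
Hence $\Ig_b$ and all the $\Ig_{b,K}$ descend to $\F_q$.

Let $Y_j\subset\Ig_b(k)$ be the preimage of $\Ig_{b,K}(\F_{q^j})$. By \eqref{eq:Frob}, $Y_j$ is the set of points fixed by some element of $\zeta^jK$. For $x\in Y_j$ this element is unique, and we write it as
$$\gamma_x=\zeta^j\kappa_x,\qquad\kappa_x\in K.$$
It is the realization of an automorphism $\pi_x$ of $h^1(A_x)$, and $\pi_x\pi_B^j$ is the Frobenius of the model of $A_x$ over $\F_{q^j}$. The element $\kappa_x$ represents the Frobenius class of the torsor $\Ig_b\to\Ig_{b,K}$ at the image of $x$.

\begin{lemma}\label{lem:rational}
For $x\in Y_j$, the element $\gamma_x$ lies over some $\gamma_0\in G^*(F)$.
\end{lemma}

\begin{proof}
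Consider the motive $h^1(A_x)\otimes_Lh^1(B)^{-1}$ with coefficients in $L$, together with its tensors $s_x$. Apply a fiber functor with values in $\overline F$-vector spaces. Any two fiber functors become isomorphic over an algebraically closed field. So, by the existence of $\eta$, the result is isomorphic to $V_{\overline F}$ with its tensors $s$.

Thus $\pi_x$ defines a point of $\mathfrak c(\overline F)$. By the same comparison, every $F$-embedding $\overline F\to\overline F_v$ sends this point to the class of $\gamma_{x,v}$. So the point is fixed by $\Gamma$.
\end{proof}

We call $x$, or its image in $\Ig_{b,K}(\F_{q^j})$, \emph{generic} if $\gamma_0$ is generic.

\section{Cohomology of Igusa varieties}\label{sec:coh}

\subsection{Monodromy away from $p$}

The argument in this subsection is that of Chai \cite{Chai}. We state it in the generality needed for \S\ref{sub:HO}.

\begin{lemma}\label{lem:cocompact}
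Let $\ell\in\Sigma$, and let $H\subset\bG_{\Q_\ell}$ be a reductive subgroup, not necessarily connected. If $H(\Q_\ell)$ is cocompact in $\bG(\Q_\ell)$, then $H=\bG_{\Q_\ell}$.
\end{lemma}

\begin{proof}
The variety $\bG/H$ is affine, and the $\bG(\Q_\ell)$-orbit of the base point is compact. A bounded polynomial on $\Q_\ell$ is constant. So every root subgroup fixes the base point, and these subgroups generate $\bG_{\Q_\ell}$.
\end{proof}

\begin{proposition}\label{prop:monodromy}
Let $Z_K\subset\Ig_{b,K}$ be a normal locally closed subvariety whose components all have positive dimension. Suppose that its preimage $Z\subset\Ig_b$ is stable under $G(\A_F^{\infty,p})$. Then $\bG(\Q_\ell)$ acts trivially on $\pi_0(Z)$ for every $\ell\in\Sigma$. In particular, the geometric monodromy group of each component of $Z_K$ contains $\prod_{\ell\in\Sigma}K_\ell$.
\end{proposition}

\begin{proof}
Write $K=K_\ell K^\ell$. We are free to shrink $K^\ell$, so it is enough to treat $\pi_0(Z/K^\ell)$. Let $S\subset\bG(\Q_\ell)$ be the stabilizer of a point of this set, and let $Z^0$ be the corresponding component of $Z_K$. The group $K_\ell$ has finitely many orbits on $\pi_0(Z/K^\ell)$, so $S$ is cocompact.

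The group $S\cap K_\ell$ is the geometric monodromy group of $H^1(A,\Q_\ell)$ over $Z^0$. So $\mathfrak s=\Lie S$ is semisimple \cite[1.3.9, 3.4.13]{Del}. Its normalizer is reductive and contains $S$. By Lemma \ref{lem:cocompact}, $\mathfrak s$ is an ideal of $\bigoplus_{v|\ell}\Lie G_{F_v}$.

Suppose that $\mathfrak s$ omits the factor at $v$. Pass to a finite \'etale cover of $Z^0$, defined over a finite field and having a rational point $z$, on which the geometric monodromy at $v$ is trivial. The $L$-linear characteristic polynomials of Frobenius have coefficients in $L$ and can be read off at $v$. So at all closed points they agree with those of the constant abelian scheme $A_z$. By the Chebotarev theorem and Zarhin's semisimplicity and isogeny theorems \cite{Zar}, $A$ is generically isogenous to $A_z$.

The $L$-action, the polarization and $\eta$ are then constant as well. So the quasi-finite map $Z^0\to\Ig(\bV)/K'$ is constant, which contradicts $\dim Z^0>0$.

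Hence $S$ is open. Being cocompact, it has finite index. The group $\bG(\Q_\ell)$ is generated by its root subgroups, which are divisible, so $S=\bG(\Q_\ell)$.
\end{proof}

\subsection{Almost all points are generic}

Fix $K$, and enlarge $q$ so that all components of $\Ig_{b,K}$ are defined over $\F_q$. The following sieve is of a familiar kind, cf.~\cite{Chav}.

\begin{lemma}\label{lem:sieve}
The number of non-generic points in $\Ig_{b,K}(\F_{q^j})$ is $o(q^{jd})$.
\end{lemma}

\begin{proof}
For each $\ell\in\Sigma$ fix a place $v|\ell$ and an embedding $\overline F\to\overline F_v$. Let $\Sigma_0\subset\Sigma$ be finite. By Proposition \ref{prop:monodromy} and the Lang--Weil estimate, the $\gamma_x$ become equidistributed among the conjugacy classes of $\prod_{\ell\in\Sigma_0}G(\cO_v/\ell^2)$ as $j\to\infty$. It is therefore enough to show that a random element of this product forces genericity, with probability tending to $1$ as $\Sigma_0$ grows.

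Let $w$ be a conjugacy class of $\Omega$. For large $\ell$, a proportion at least $1/(2|\Omega|)$ of $G(\F_\ell)$ consists of regular elements in tori of type $w$. If $\gamma_{x,v}$ reduces to such an element, then $\gamma_0$ is regular, and the Frobenius at $v$ acts on $X_*(T)$ by an element of $w$. With probability tending to $1$, every class $w$ occurs. A subgroup of a finite group that meets every conjugacy class is the whole group. This gives condition (1) of Definition \ref{def:generic}.

Now let $G$ have type $C_n$. The function $\det(g^2-1)$ on $\mathrm{Sp}_{2n}$ has a rational zero at which its differential is nonzero. For example, take the sum of a nontrivial unipotent element of $\mathrm{SL}_2$ and an element without the eigenvalues $\pm1$. By the Lang--Weil estimate, this function has valuation exactly $1$ with probability $\gg1/\ell$. Since $\sum_{\ell\in\Sigma}1/\ell$ diverges, condition (2) also holds with probability tending to $1$.
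\end{proof}

\subsection{Counting generic points}\label{sub:count}

Let $x,y\in Y_j$. Consider the $L$-linear morphisms $\theta:h^1(A_x)\to h^1(A_y)$ with $\theta\pi_x=\pi_y\theta$. They form an $F$-vector space, which we view as an affine space over $F$. Let $I_{x,y}$ be the closed subscheme defined by two conditions: $\theta$ is an isometry, and $(\theta\oplus1)^{\boxtimes a}$ intertwines $s_x$ and $s_y$ for all $s\in\cR$. These equations are defined over $F$ by Lemma \ref{lem:points}.

By Tate's theorem over $\F_{q^j}$, in its $\ell$-adic and $p$-adic forms,
\begin{equation}\label{eq:Tate}
(I_{x,y})_{F_v}\simeq\{g:\ g\gamma_{x,v}g^{-1}=\gamma_{y,v}\},
\end{equation}
where $g$ ranges over $G_{F_v}$ for finite $v\ne p$, and over $J_b$ for $v=p$.

We call $x$ and $y$ \emph{isogenous} if $I_{x,y}(F)\ne\emptyset$. This holds if and only if $y=xg$ and $\gamma_y=g^{-1}\gamma_xg$ for some $g\in\cG$.

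Let $\phi$ be as in \S\ref{sub:estimate}. For generic $\gamma_0$, let $N_j(\gamma_0)$ be the number of points of $\Ig_{b,K}(\F_{q^j})=Y_j/K$ for which $\gamma_x$ lies over $\gamma_0$ and $\phi(\kappa_{x,p})=1$.

\begin{proposition}\label{prop:count}
If $N_j(\gamma_0)\ne0$, then the centralizer $T$ of $\gamma_0$ is compact at infinity and
$$N_j(\gamma_0)\le a(\gamma_0)\,SO_{\gamma_0}(\Phi_j).$$
\end{proposition}

\begin{proof}
Fix $x\in Y_j$ such that $\gamma_x$ lies over $\gamma_0$.

\emph{The automorphism group.} The torus $T$ has no proper nontrivial subtorus over $F$, because $\Omega$ acts irreducibly on $X_*(T)_\Q$. The element $\gamma_0$ has infinite order, because $b$ is non-basic. So $\gamma_0$ generates a Zariski dense subgroup of $T$.

Consider the Zariski closure of the group generated by $(\pi_x,\gamma_0)$ in $I_{x,x}\times T$. By \eqref{eq:Tate}, over each $F_v$ it is the graph of the canonical isomorphism between centralizers. So it identifies $I_{x,x}$ with $T$ over $F$, compatibly with the local identifications. Positivity of the Rosati involution shows that $T$ is compact at infinity.

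\emph{The points in one isogeny class.} The class of $x$ in $Y_j/K$ is
$$T(F)\backslash\{g\in\cG/K:\ g^{-1}\gamma_xg\in\zeta^jK\}.$$
Here $T(F)$ acts freely, since $K$ acts freely on $\Ig_b$. So this class contributes exactly
$$\vol\big(T(F)\backslash T(\A_F^\infty)\big)\,O_{\gamma_x}(\Phi_j)$$
to $N_j(\gamma_0)$. The same holds for every other isogeny class over $\gamma_0$.

\emph{The set of isogeny classes.} Let $\gamma_y$ also lie over $\gamma_0$. We saw in \S\ref{sub:estimate} that $\gamma_x$ and $\gamma_y$ are stably conjugate in $\cG$. So $I_{x,y}$ is a $T$-torsor. Its class in $H^1(F,T)$ determines the isogeny class of $y$, because $I_{y,z}$ is the scheme of isomorphisms of torsors from $I_{x,y}$ to $I_{x,z}$. By \eqref{eq:Tate}, the finite local components of this class give the position of $\gamma_y$ in the stable class of $\gamma_x$.

We claim that the component at a real place $v$ is trivial. The complex points of $I_{x,y}$ are the $L\otimes_FF_v$-linear isomorphisms $\theta$ that respect $\pi$ and $\cR$. The real points are the isometries among them. Given a complex point $\theta$, let $\theta^*$ be its adjoint. Since $\cR$ is stable under adjoints, $\theta^*\theta$ lies in $T(\C)$. It is positive definite by positivity of the Rosati involution. An algebraic group containing a positive definite operator contains all its real powers. So $\theta(\theta^*\theta)^{-1/2}$ is a real point of $I_{x,y}$, proving the claim.

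By \eqref{eq:TN}, the conjugacy classes of the $\gamma_y$ all lie in one packet. Each of them arises from at most $|\ker^1(F,T)|$ isogeny classes. Since $\Phi_j\ge0$, Lemma \ref{lem:packet} gives the inequality.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thmB}}

Let $m$ be the number of connected components of $\Ig_{b,K}$. By Proposition \ref{prop:nonempty}, $m\ge1$. It suffices to show that $m\le1$ for every $K$.

Let $Z$ be a component, viewed over $\F_q$. It is geometrically irreducible of dimension $d$ by Proposition \ref{prop:local}. Let $\Pi_Z\subset K_p$ be its arithmetic monodromy group at $p$, with its Haar probability measure. For a locally constant class function $\psi$ on $\Pi_Z$, the Chebotarev theorem says that
\begin{equation}\label{eq:Cheb}
\lim_{n\to\infty}\frac1n\sum_{j=1}^nq^{-jd}\sum_{x\in Z(\F_{q^j})}\psi(\kappa_{x,p})=\int_{\Pi_Z}\psi .
\end{equation}

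Let $D$ be the Weyl discriminant of $J_b$. If $x$ is generic, then $D(\kappa_{x,p})\ne0$. By \eqref{eq:Cheb} and Lemma \ref{lem:sieve}, $D$ cannot vanish on a nonempty open subset of $\Pi_Z$. Since $D$ is an analytic function on the $p$-adic Lie group $\Pi_Z$, its zero set has measure zero.

Given $\varepsilon>0$, let $\phi$ be the characteristic function of $\{\kappa\in K_p:|D(\kappa)|\ge\delta\}$. Choose $\delta>0$ so small that $\int_{\Pi_Z}\phi\ge1-\varepsilon$ for all $Z$. By \eqref{eq:Cheb} and Lemma \ref{lem:sieve},
$$\limsup_{j\to\infty}\ q^{-jd}\sum_{\gamma_0\text{ generic}}N_j(\gamma_0)\ge m(1-\varepsilon).$$
By Propositions \ref{prop:count} and \ref{prop:estimate}, the left side is at most $1$. Letting $\varepsilon\to0$ gives $m\le1$. \qed

\section{Applications to geometry}\label{sec:apps}

\subsection{Irreducibility of Igusa varieties}

\begin{proof}[Proof of Theorem \ref{thmC}]
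The variety $\Ig_{b,K}$ is normal by Theorem \ref{thmA} and connected by Theorem \ref{thmB}. So it is irreducible. The monodromy group is all of $K$ because the $K$-torsor $\Ig_b$ is connected.
\end{proof}

\subsection{The Hecke orbit conjecture}\label{sub:HO}

Choose a lattice $\Lambda\subset\bV_p$ that is the direct sum of its isoclinic parts. Let $C$ be the corresponding central leaf in $\cM_{\Lambda,k}$, at a small finite level. Its completion at a point is a quotient of $\widetilde U$, on which $\Aut(\Lambda)$ acts by conjugation. We need the following results.

\begin{theorem}\label{thm:DvH}
Let $X\subset C$ be a smooth connected locally closed subvariety, and let $z\in X(k)$.
\begin{enumerate}
\item \textup{(Chai--Oort, see \cite[\S7]{DvH})} Suppose that $\widehat X_z$ is stable under a $p$-adic Lie subgroup of $\Aut(\Lambda)$ whose Lie algebra has no trivial subquotient on $\mathfrak u$. Then $\widehat X_z$ is the strongly Tate-linear subvariety attached to a Frobenius-stable Lie subalgebra $\mathfrak b\subset\mathfrak u$. Its dimension is minus the sum of the slopes of $\mathfrak b$.
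\item \textup{(\cite[\S6]{DvH})} In this case $\mathfrak b$ contains the Lie algebra of the monodromy group of $H^1_\cris(A)$ over $\widehat X_z$.
\item \textup{(\cite[Thm.~II]{DvH}, \cite{DA23})} This local monodromy group is the unipotent radical of the stabilizer of the slope filtration in $H^\dagger$, the monodromy group of the overconvergent $F$-isocrystal $H^1_\cris(A)$ over $X$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thmD}]
Let $x\in\Ig_b(k)$, and let $\overline Z_K\subset\Ig_{b,K}$ be the closure of the image of its orbit. By Theorem \ref{thmC}, it suffices to show that $\dim\overline Z_K\ge d$ for all small $K$. We may assume that $K_p$ stabilizes $\Lambda$.

\emph{The orbit is infinite.} For $j$ sufficiently divisible, the stabilizer of $x$ in $\cG$ is $I_{x,x}(F)$. If $\overline Z_K$ were finite, this group would be cocompact in $G(\A_F^{\infty,p})$. The centralizer of $\gamma_{x,\ell}$ would then be cocompact in $\bG(\Q_\ell)$ for $\ell\in\Sigma$. By Lemma \ref{lem:cocompact}, $\gamma_{x,\ell}$ would be central, so $\pi_x$ would have finite order. This is impossible, as $b$ is non-basic.

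So we may let $Z_K$ be the normal locus in the union of the components of $\overline Z_K$ of maximal dimension. Its preimage $Z\subset\Ig_b$ is stable under $G(\A_F^{\infty,p})\times K_p$, and Proposition \ref{prop:monodromy} applies to it.

The map $Z_K\to C$ is quasi-finite up to perfection. Let $X$ be a smooth connected open subvariety of the closure of its image, so small that $Z_K$ is a finite \'etale cover of its perfection over $X$. Choose $y\in Z(k)$ with image $z\in X(k)$.

\emph{Local symmetries.} Let $g\in I_{y,y}(F)$ with $g_p\in K_p$. Then $g$ preserves $Z$, and $yug=y\,g_p^{-1}ug_p$ for $u\in\widetilde U$. So $g_p$ preserves $\widehat X_z$.

The closure of $I_{y,y}(F)$ in $I_{y,y}(F_p)$ is open \cite[\S7.3]{PR}. By \eqref{eq:Tate}, the group $I_{y,y}(F_p)$ contains the center of $J_b(F_p)$. Hence $\widehat X_z$ is stable under an open subgroup of $(r\nu_b)(\Z_p^\times)$. All weights of $\nu_b$ on $\mathfrak u$ are nonzero, so Theorem \ref{thm:DvH} (1) applies.

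\emph{Monodromy.} On a finite \'etale cover of $X$, the elements of $\cR$ are endomorphisms of the $F$-isocrystal $H^1_\cris(A\times B)^{\boxtimes a}$. They are overconvergent by \cite{Ked}. So the derived group of the identity component of $H^\dagger$ is contained in $\bG$.

By \cite[Thm.~1.2.1]{DA20}, this derived group has the same dimension as its $\ell$-adic analogue. That dimension is $\dim\bG$ by Proposition \ref{prop:monodromy}. Thus $H^\dagger\supset\bG$. Parts (2) and (3) of Theorem \ref{thm:DvH} now give $\mathfrak b\supset\mathfrak u_G$. By part (1), $\dim X\ge d$.
\end{proof}

\end{document}
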